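\documentclass[11pt,a4paper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide,hyperref}
\usepackage[shortlabels]{enumitem}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{coro}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\R}{\mathbb R}
\newcommand{\BE}{\mathbb E}
\newcommand{\BF}{\mathbb F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\dx}{\,\mathrm d}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Quasilinear kinetic equations with natural growth]{Gradient estimates and global well-posedness for quasilinear kinetic equations with natural growth}
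\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish a kinetic counterpart of the Ladyzhenskaya--Ural'tseva theory. We consider Kolmogorov equations in non-divergence form whose uniformly elliptic diffusion matrix depends on the solution and on its velocity gradient, with lower order terms of quadratic growth. We prove an interior H\"older estimate for the velocity gradient of bounded solutions, in every dimension and for every ellipticity ratio. The proof rests on a Liouville theorem, which we derive from Galilean invariance. We deduce global well-posedness for data of arbitrary size. For large integrability exponents, the quasilinear operator together with the initial trace is a homeomorphism from the space of kinetic maximal $L^p_\mu(L^q)$-regularity onto the space of data.
\end{abstract}

\maketitle

{\centering \textbf{AMS subject classification.} 35K59, 35K65, 35B45, 35B53, 35B65 \par}
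\vspace{1em}
\textbf{Keywords.} quasilinear kinetic equations, natural growth, gradient estimates, Liouville theorem, kinetic maximal $L^p$-regularity, global existence

\section{Introduction}

The aim of this article is to solve, globally in time and for data of arbitrary size, the quasilinear kinetic equation
\begin{equation}\label{eq:main}
\begin{cases}
\partial_t u+v\cdot\nabla_x u=a(z,u,\nabla_v u):\nabla_v^2u+b(z,u,\nabla_v u)+f\\
u(0)=u_0,
\end{cases}
\end{equation}
where $z=(t,x,v)\in(0,T)\times\R^n\times\R^n$ and the matrix $a$ is uniformly elliptic. A functional setting for such problems was developed by Niebel and Zacher \cite{NZ}. They showed that the solution of the Kolmogorov equation, which is the case $a=\mathrm{Id}$, $b=0$, belongs to
\[
\BE_\mu(0,T)=\{u\colon u,\ \nabla_v^2u,\ \partial_tu+v\cdot\nabla_xu\in\BF_\mu(0,T)\},\qquad \BF_\mu(0,T)=L^p_\mu((0,T);L^q(\R^{2n})),
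\]
if and only if $f\in\BF_\mu(0,T)$ and $u_0$ lies in an anisotropic Besov space $X_{\gamma,\mu}$. From this they obtained short-time existence for quasilinear equations. Whether these solutions persist is a question of a priori estimates. For \eqref{eq:main} one needs a bound and a modulus of continuity for $\nabla_vu$.

It is instructive to look first at functions which do not depend on $x$. Then \eqref{eq:main} is uniformly parabolic, and the answer is given by the theory of Ladyzhenskaya and Ural'tseva \cite{LSU,LU}, completed by the theorem of Krylov and Safonov \cite{KS}. Denote the arguments of $a$ and $b$ by $(z,s,\xi)$. Under the \emph{natural growth conditions}
\begin{equation}\label{eq:natural}
(1+|\xi|)|\nabla_\xi a|+|\partial_sa|+\frac{|\nabla_va|}{1+|\xi|}+\frac{|b|}{1+|\xi|^2}\le K,
\end{equation}
a bound for $u$ implies a H\"older estimate for its gradient, and global existence follows. The proof treats functions of the gradient as subsolutions. In the kinetic case this breaks down, because the equation for $\partial_{v_i}u$ contains $\partial_{x_i}u$. For the kinetic scaling this is a derivative of third order, and under our assumptions it need not exist as a function.

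Several nonlinear kinetic models have been solved globally by means of the De Giorgi estimate for equations in divergence form \cite{GIMV}, see \cite{AZ,GH,IM}. In these models the diffusion matrix does not involve $\nabla_vu$, so that a H\"older estimate for $u$ gives access to the linear theory. Fluxes which are nonlinear in the gradient are studied in \cite{DNZ,GN}. The work closest to ours is that of Kim, Lee and Nowak \cite{KLN}. They prove gradient estimates for operators $\nabla_v\cdot A(z,\nabla_vu)$ with Dini or H\"older continuous dependence on $z$, without dependence on $u$ and without quadratic terms. Their method uses the divergence structure. In non-divergence form, the H\"older estimate for $u$ itself became available only recently, through the kinetic Krylov--Safonov theorem of Hao and Zhang \cite{HZ}; see also \cite{LMMNSZ} for an exposition of a proof attributed there to the AI system Astra. To our knowledge, neither a gradient estimate nor a large-data existence theorem was known for \eqref{eq:main} under natural growth conditions.

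We prove both. Theorem \ref{thm:grad} states that every solution in a kinetic cylinder $Q_1$ satisfies
\[
|\nabla_vu(z)|\le C,\qquad |\nabla_vu(z)-\nabla_vu(z')|\le C\,d(z,z')^{1-\frac{4n+2}{m}},\qquad z,z'\in Q_{1/2},
\]
where $d$ is the kinetic distance, $m$ is large, and $C$ depends only on the structure of the equation, on $\norm{u}_\infty$ and on $\norm{f}_m$. The matrix $a$ needs only to be continuous in $(z,s)$, and $b$ enters only through its size. Theorem \ref{thm:global} gives global well-posedness in $\BE_\mu(0,T)$, under a one-sided condition on $b$ which keeps $u$ bounded. For bounded $f$ it covers all exponents used for the quasilinear example in \cite{NZ}. If $p$ and $q$ are large, then
\[
\BE_\mu(0,T)\ni u\longmapsto (f,u_0)\in\BF_\mu(0,T)\times X_{\gamma,\mu}
\]
is a homeomorphism for every $T<\infty$. Thus the linear characterization of \cite{NZ} remains true for this whole class of quasilinear operators.

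The main idea is to dispose of the variable $x$ only after a blow-up. A failure of the gradient estimate produces a Lipschitz continuous ancient solution of
\[
\partial_tu+v\cdot\nabla_xu=A(\nabla_vu):\nabla_v^2u,
\]
where $A$ may be discontinuous at the origin. The Galilean transform $u(t,x+(t-t_0)h,v+h)$ is again a solution, and at time $t_0$ it is a translate of $u$ in velocity alone. A comparison principle therefore turns the Lipschitz constant $L$ in $v$ into the Lipschitz constant $2L/(t-t_0)$ in $x$. Letting $t_0\to-\infty$ removes the variable $x$, and a parabolic argument shows that $u$ is affine. This Liouville theorem tells us that solutions of \eqref{eq:main} are close to affine functions at certain scales. An improvement of flatness then shows that their slope cannot grow appreciably at smaller scales.

Our constants come from compactness and are not explicit. The lower bound for $m$ is inherited from \cite{HZ} and depends on the ellipticity ratio. Uniform ellipticity and the one-sided condition on $b$ exclude the Landau equation.

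The article is organized as follows. Section \ref{sec:linear} contains the linear results on which we rely. We prove the Liouville theorem in Section \ref{sec:liouville} and the gradient estimate in Section \ref{sec:grad}. Section \ref{sec:global} is devoted to global well-posedness and Section \ref{sec:appl} to examples. Three technical proofs are given in the appendix.

We write $Y=\partial_t+v\cdot\nabla_x$ and $a:X=\mathrm{Tr}(aX)$, and we use the Frobenius norm for matrices. The numbers $0<\lambda\le\Lambda$ are fixed, and $\cE$ is the set of symmetric $n\times n$ matrices with eigenvalues in $[\lambda,\Lambda]$. We set
\[
\cM^+(X)=\max_{a\in\cE}a:X,\qquad \cM^-(X)=\min_{a\in\cE}a:X,\qquad \cP^\pm u=Yu-\cM^\pm(\nabla_v^2u).
\]
The norm of $g$ in $L^p_\mu$ is that of $t^{1-\mu}g$ in $L^p$, and $C_0$ denotes the continuous functions vanishing at infinity. The value of the constants $c$ and $C$ may differ between occurrences.

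\section{Kinetic geometry and the linear Kolmogorov equation}\label{sec:linear}

The vector fields $Y$ and $\nabla_v$ are left invariant for the group law
\[
(t,x,v)\circ(t',x',v')=(t+t',x+x'+t'v,v+v'),
\]
and homogeneous of degrees two and one for the dilations $\delta_r(t,x,v)=(r^2t,r^3x,rv)$. We put
\[
\norm{z}=\max\{|t|^{1/2},|x|^{1/3},|v|\},\qquad d(z,z')=\max\{\norm{z^{-1}\circ z'},\norm{z'^{-1}\circ z}\},
\]
as well as $Q_r=(-r^2,0]\times B_{r^3}\times B_r$ and $Q_r(z)=z\circ Q_r$. Note that $\norm{z\circ z'}\le\norm{z}+\norm{z'}$ and $\norm{z^{-1}}\le2\norm{z}$. Lipschitz and uniform continuity in $z$ always refer to $d$.

By a \emph{domain} we mean a relatively open subset $D$ of a slab $(t_0,t_1]\times\R^{2n}$. We write $u\in S^m(D)$ if $u$, $\nabla_vu$, $\nabla_v^2u$ and $Yu$ belong to $L^m$ on compact subsets of $D$. If $m>4n+2$, then $u$ is locally Lipschitz continuous and $\nabla_vu$ is continuous, see Lemma \ref{lem:embed}.

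Let $p,q\in(1,\infty)$ and $\mu\in(1/p,1]$ satisfy
\begin{equation}\label{eq:exponents}
\mu-\frac1p>\frac12+\frac{2n}{q}.
\end{equation}
The space $X_{\gamma,\mu}={}^{\mathrm{kin}}B^{\mu-1/p,2}_{qp}(\R^{2n})$ is the anisotropic Besov space of order $\frac23(\mu-1/p)$ in $x$ and $2(\mu-1/p)$ in $v$. We set $V=\{g\colon g,\nabla_vg\in C_0(\R^{2n})\cap L^q(\R^{2n})\}$. The following is proved in \cite[Sections 6, 8 and 10]{NZ}; for the weighted mixed-norm estimate see also \cite{DY}.

\begin{theorem}\label{thm:NZ}
Let $T\in(0,\infty)$ and assume \eqref{eq:exponents}.
\begin{enumerate}[(i)]
\item We have $\BE_\mu(0,T)\hookrightarrow C([0,T];X_{\gamma,\mu})$ and $X_{\gamma,\mu}\hookrightarrow V$.
\item If $\bar a\colon[0,T]\times\R^{2n}\to\cE$ is uniformly continuous and $\bar b,\bar c$ are bounded and measurable, then
$u\mapsto(Yu-\bar a:\nabla_v^2u-\bar b\cdot\nabla_vu-\bar cu,\,u(0))$
is an isomorphism from $\BE_\mu(0,T)$ onto $\BF_\mu(0,T)\times X_{\gamma,\mu}$.
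\end{enumerate}
\end{theorem}

In \cite{NZ} the hypothesis is that $\bar a(t,x+tv,v)$ is uniformly continuous in the Euclidean sense. This is equivalent to ours, since
\[
(t,x+tv,v)^{-1}\circ(t',x'+t'v',v')=(t'-t,\,x'-x+t'(v'-v),\,v'-v).
\]
Every function in $C([0,T];C_0(\R^{2n}))$ is uniformly continuous.

The second result we use is due to Hao and Zhang. Let $Q^-=(-10,-9]\times B_1\times B_1$.

\begin{theorem}\label{thm:HZ}
There are $m_0>2n+1$, $\epsilon_0>0$, $R_0\ge4$ and $C$, depending only on $n,\lambda,\Lambda$, with the following properties. Let $\bar a\colon\R^{1+2n}\to\cE$ be smooth and constant outside a compact set, and put $\vartheta=1-(2n+1)/m_0$.
\begin{enumerate}[(i)]
\item If $0\le g\in C_c^\infty(\R^{1+2n})$, the bounded smooth solution of $Y\psi-\bar a:\nabla_v^2\psi=g$ for $t>t_0$, $\psi(t_0)=0$, satisfies $0\le\psi\le C(t-t_0)^\vartheta\norm{g}_{m_0}$.
\item If $w$ is smooth, $w\ge0$ and $Yw-\bar a:\nabla_v^2w\ge0$ on $\overline{Q}_{R_0}$, then $\norm{w}_{L^{\epsilon_0}(Q^-)}\le C\inf_{Q_1}w$.
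\end{enumerate}
\end{theorem}

Part (i) is the density estimate \cite[Theorem 2.7]{HZ}, combined with the stochastic representation of $\psi$ and H\"older's inequality; compare \cite[Theorem 1.1]{LMMNSZ}. Part (ii) is \cite[Theorem 1.1(i)]{HZ} after the substitution $(t,x)\mapsto(-10-t,-x)$. There the supersolution is also defined at later times, which we arrange by extending it as $w(0,x,v)+ct$ with $c$ large.

We call $m$ \emph{admissible} if $m_0\le m<\infty$ and $m>4n+2$. From now on $m$ is admissible. The next proposition follows by approximation and is proved in the appendix.

\begin{prop}\label{prop:ABP}
There is $C=C(n,\lambda,\Lambda)$ such that the following holds.
\begin{enumerate}[(i)]
\item Let $D$ be a domain in $(t_0,t_1]\times\R^{2n}$ and let $w\in S^m(D)$ be such that $\{w\ge\epsilon\}$ is compact for all $\epsilon>0$. Then
$\sup_Dw\le C(t_1-t_0)^\vartheta\norm{(\cP^+w)_+}_{L^{m_0}(\{w>0\})}$.
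\item If $0\le w\in S^m(Q_{2R_0})$, then
$\norm{w}_{L^{\epsilon_0}(Q^-)}\le C\inf_{Q_1}w+C\norm{(\cP^-w)_-}_{L^{m_0}(Q_{2R_0})}$.
\end{enumerate}
\end{prop}

\begin{coro}\label{cor:holder}
Let $K,M>0$, let $\bar a\colon Q_1\to\cE$ be measurable and let $u\in S^m(Q_1)$ satisfy
\[
|Yu-\bar a:\nabla_v^2u|\le K|\nabla_vu|^2+|f|,\qquad \norm{u}_\infty+\norm{f}_m\le M.
\]
There are $\alpha\in(0,1)$ and $C$, depending only on $n,\lambda,\Lambda,m,K,M$, such that $\osc_{Q_r(z)}u\le C(r/\rho)^\alpha$ whenever $r\le\rho$ and $Q_\rho(z)\subset Q_1$.
\end{coro}

\begin{proof}
Let $Q=Q_{2R_0r}(z)\subset Q_1$. One of the functions $u-\inf_Qu$ and $\sup_Qu-u$, say $h$, is at least $\frac12\osc_Qu$ on half of $z\circ\delta_rQ^-$. With $\nu=K/\lambda$, the function $w=(1-e^{-\nu h})/\nu$ satisfies $\cP^-w\ge-|f|$ and $e^{-2\nu M}h\le w\le h$ in $Q$. The rescaled Proposition \ref{prop:ABP}(ii) gives
\[
\osc_{Q_r(z)}u\le(1-c)\osc_{Q_{2R_0r}(z)}u+CMr^{2-\frac{4n+2}{m}}
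\]
with $c\in(0,1)$. The claim follows by iteration.
\end{proof}

We shall pass to limits without knowing that the gradients converge. This is done by the following variant of the stability argument in \cite{CCKS}.

\begin{lemma}\label{lem:stab}
Let $D$ be open, let $w_k\in S^m(D)$ converge locally uniformly to $w$, and let $\bar a_k\colon D\to\cE$ be measurable with $g_k:=Yw_k-\bar a_k:\nabla_v^2w_k\to0$ in $L^m_{\mathrm{loc}}(D)$. Let $\phi$ be smooth and let $w-\phi$ have a local maximum at $z_*\in D$.
\begin{enumerate}[(i)]
\item We have $\cP^+\phi(z_*)\le0$.
\item Suppose that there are $a_*\in\cE$, $c\ge0$ and $\epsilon_k\to0$ with $|\bar a_k-a_*|\le\epsilon_k+c|\nabla_vw_k-\nabla_v\phi(z_*)|$ in a fixed neighbourhood of $z_*$. Then $Y\phi\le a_*:\nabla_v^2\phi$ at $z_*$.
\end{enumerate}
At a local minimum the reverse inequalities hold, with $\cP^-$ in place of $\cP^+$.
\end{lemma}

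\begin{proof}
We may assume that the maximum is strict and equal to zero. Put $h_k=w_k-\phi$. If either conclusion fails, there are $\delta,c'>0$ and a small Euclidean ball $B$ around $z_*$ on which, for large $k$,
\[
Y\phi-\bar a_k:\nabla_v^2\phi\ge\delta-c'|\nabla_vh_k|\ge-\lambda\nu|\nabla_vh_k|^2,\qquad\nu=\frac{c'^2}{4\delta\lambda}.
\]
Choose $\tau>0$ with $w-\phi<-\tau$ on $\partial B$ and set $H_k=e^{\nu(h_k+\tau)}-1$. For large $k$ we have $\cP^+H_k\le C|g_k|$ in $B$ and $H_k<0$ on $\partial B$. By Proposition \ref{prop:ABP}(i), $\limsup H_k(z_*)\le0$. This contradicts $H_k(z_*)\to e^{\nu\tau}-1$. For minima we change signs.
\end{proof}

\section{A Liouville theorem for quasilinear Kolmogorov equations}\label{sec:liouville}

Let $A\colon\R^n\setminus\{0\}\to\cE$ satisfy
\begin{equation}\label{eq:A}
|A(\xi)-A(\xi')|\le K\frac{|\xi-\xi'|}{|\xi|+|\xi'|}.
\end{equation}
We study the equation
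\begin{equation}\label{eq:limit}
Yu=A(\nabla_vu):\nabla_v^2u\quad\text{in }(-\infty,0)\times\R^{2n}.
\end{equation}
Put $F^\pm(\xi,X)=A(\xi):X$ for $\xi\ne0$ and $F^\pm(0,X)=\cM^\pm(X)$. A continuous function $u$ is a \emph{viscosity solution} if, for smooth $\phi$, we have $Y\phi\le F^+(\nabla_v\phi,\nabla_v^2\phi)$ at local maxima of $u-\phi$ and $Y\phi\ge F^-(\nabla_v\phi,\nabla_v^2\phi)$ at local minima. As $F^+$ is upper and $F^-$ is lower semicontinuous, these inequalities are stable under locally uniform limits and extend to the closed parabolic semijets $\overline P^{2,\pm}$ of \cite[Section 8]{CIL}.

\begin{theorem}\label{thm:liouville}
Let $u$ be a viscosity solution of \eqref{eq:limit} with $|u(z)-u(z')|\le Ld(z,z')$ on $(-\infty,0]\times\R^{2n}$. Then $u=c+\xi\cdot v$ for some $c\in\R$ and $\xi\in\R^n$.
\end{theorem}

We use the theorem of sums \cite[Theorem 8.3]{CIL} in the following form. Suppose that $u_1(t,y_1)-u_2(t,y_2)-\Psi(t,y_1,y_2)$ has an interior local maximum, let $H$ be the spatial Hessian of the smooth function $\Psi$ at that point, and let $\iota>0$. Then there are $(\tau_1,\nabla_{y_1}\Psi,X_1)\in\overline P^{2,+}u_1$ and $(\tau_2,-\nabla_{y_2}\Psi,X_2)\in\overline P^{2,-}u_2$ with
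\[
\tau_1-\tau_2=\partial_t\Psi,\qquad\diag(X_1,-X_2)\le H+\iota H^2.
\]
Its hypothesis, a one-sided bound for the time component of a semijet in terms of the other components, follows in both applications from the equation.

\begin{prop}\label{prop:nox}
Under the assumptions of Theorem \ref{thm:liouville}, $u$ does not depend on $x$.
\end{prop}

\begin{proof}
Fix $t_0<0$ and $h\in\R^n$, and let $\tilde u(t,x,v)=u(t,x+(t-t_0)h,v+h)$. This is the left translate of $u$ by $(0,-t_0h,h)$, so it is a solution with Lipschitz constant $L$. The difference $\tilde u-u$ is bounded for $t\in[t_0,0]$, and it is at most $L|h|$ for $t=t_0$. We claim that
\begin{equation}\label{eq:comparison}
\tilde u-u\le L|h|\quad\text{on }[t_0,0)\times\R^{2n}.
\end{equation}
If not, then $S:=\sup(\tilde u-u-\eta/|t|)>L|h|$ for some $\eta>0$, the supremum being taken over this set. We use a quartic penalization, as in \cite{CGG}. Write $y=x-x'$, $w=v-v'$ and
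\[
\psi=\epsilon^{-1}e^{4(t-t_0)}(|y|^4+|w|^4),\qquad\Phi=\tilde u(t,x,v)-u(t,x',v')-\psi-\frac{\eta}{|t|}.
\]
Fix $\epsilon>0$ so small that $L(|y|^{1/3}+|w|)-\psi<S-L|h|$ for all $y,w$ and $t\ge t_0$. We have $S\le\sup\Phi<\infty$. Along a maximizing sequence $(t_j,x_j,v_j,x_j',v_j')$, the differences $y_j,w_j$ are bounded and $t_j$ stays away from $0$. We compose both functions with the left translation
\[
(t,x,v)\mapsto(t,x+x_j+(t-t_j)v_j,v+v_j),
\]
which preserves $t$, $y$ and $w$, and subtract $u(t_j,x_j,v_j)$ from both. By the Arzel\`a--Ascoli theorem a subsequence converges to a pair of solutions, again denoted by $\tilde u,u$. They have Lipschitz constant $L$, they satisfy $\tilde u-u\le L|h|$ at $t_0$, and now $\Phi$ attains a maximum of size at least $S$. By the choice of $\epsilon$ this happens at a time $t\in(t_0,0)$.

Apply the theorem of sums, and let $Z_1,Z_2$ be the velocity blocks of $X_1,X_2$. In the variables $(x,v,x',v')$, all vectors $(0,\zeta,0,\zeta)$ lie in the kernel of $H$, whence $Z_1\le Z_2$. The common velocity gradient $\xi=\nabla_w\psi$ vanishes only if $w=0$. In that case $(0,\zeta,0,0)$ and $(0,0,0,\zeta)$ lie in the kernel of $H$ as well, whence $Z_1\le0\le Z_2$. In both cases, subtracting the viscosity inequalities gives
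\[
\frac{\eta}{t^2}+\partial_t\psi+w\cdot\nabla_y\psi\le F^+(\xi,Z_1)-F^-(\xi,Z_2)\le0.
\]
This is impossible, because $|w\cdot\nabla_y\psi|\le4\psi=\partial_t\psi$. Thus \eqref{eq:comparison} holds.

We return to the original function and take $h=y/(t-t_0)$ in \eqref{eq:comparison}. Together with the Lipschitz bound in $v$ this yields
\[
u(t,x+y,v)-u(t,x,v)\le\frac{2L|y|}{t-t_0}
\]
for all $y\in\R^n$. It remains to let $t_0\to-\infty$.
\end{proof}

We are left with a solution $u(t,v)$ of $\partial_tu=A(\nabla u):\nabla^2u$. If it does not depend on $v$, test functions of $t$ alone show that it is constant. Otherwise, since \eqref{eq:A} is invariant under dilations of $\xi$, we may normalize the essential supremum of $|\nabla u|$ to be $1$. Then there are a unit vector $e$ and a sequence of points of differentiability along which $\nabla u\to e$. The next step combines a Bernstein-type argument in the spirit of \cite{IL} with the weak Harnack inequality. A related strategy is used for the normalized $p$-Laplacian in \cite{JS}.

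\begin{prop}\label{prop:blowdown}
In this situation $R^{-1}\osc_{Q_R}(u-e\cdot v)\to0$ as $R\to\infty$.
\end{prop}

\begin{proof}
For $h>0$ we define the continuous functions
\[
D_hu=\frac{u(t,v+2he)-u(t,v)}{2h},\qquad g=\max_{\zeta\in\R^n}\Big[\frac{u(t,v+h\zeta)-u(t,v)}{h}+e\cdot\zeta-\frac{|\zeta|^2}{2}\Big].
\]
The bracket equals
\[
2-\frac12(|\zeta|-2)^2-(|\zeta|-e\cdot\zeta)-\Big(|\zeta|-\frac{u(t,v+h\zeta)-u(t,v)}{h}\Big),
\]
and the three subtracted terms are nonnegative. Hence $0\le g\le2$. At a maximizer their sum is $\delta:=2-g$, so that $|\zeta-2e|\le2\sqrt\delta$ and $2D_hu\ge|\zeta|-\delta-|\zeta-2e|\ge2-6\sqrt\delta$. Using also the competitor $\zeta=2e$, we obtain
\begin{equation}\label{eq:gD}
1-3\sqrt{2-g}\le D_hu\le g/2.
\end{equation}
In particular, $s_h:=\sup g\to2$ as $h\to0$. Let $h$ be so small that $s_h>31/16$.

\textbf{Claim:} There is $K_1>0$ such that $\partial_tg\le\cM^+(\nabla^2g)+K_1|\nabla g|^2$ in the viscosity sense on $\{g>31/16\}$.

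Let $g-\phi$ have a local maximum at a point $(t,v)$ of this set, with maximizer $\zeta$. Then $\xi=\zeta-e$ satisfies $|\xi|\ge1/2$, and
\[
u(t,v')-(u+h\phi)(t,v)+e\cdot(v'-v)-\frac{|v'-v|^2}{2h}
\]
has a local maximum at this point with $v'=v+h\zeta$. The theorem of sums with $\iota=h$ provides $\tau$, $X_1$ and $X_2$ with
\[
X_1\zeta_1\cdot\zeta_1-X_2\zeta_2\cdot\zeta_2\le\frac3h|\zeta_1-\zeta_2|^2\quad\text{for all }\zeta_1,\zeta_2\in\R^n,
\]
and with $\tau\le A_1:X_1$ and $\tau-h\partial_t\phi\ge A_2:(X_2-h\nabla^2\phi)$. Here $A_1=A(\xi)$ and $A_2=A(\xi-h\nabla\phi)$, except that $A_2$ is some element of $\cE$ if $\xi=h\nabla\phi$. In either case $|A_1-A_2|\le Ch|\nabla\phi|$, since $|\xi|\ge1/2$. We insert the columns of $A_1^{1/2}$ and $A_2^{1/2}$ for $\zeta_1$ and $\zeta_2$. As the square root is Lipschitz continuous on $\cE$, we find
\[
h\partial_t\phi-hA_2:\nabla^2\phi\le A_1:X_1-A_2:X_2\le\frac3h|A_1^{1/2}-A_2^{1/2}|^2\le K_1h|\nabla\phi|^2.
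\]
This proves the claim.

Let $\nu=K_1/\lambda$ and $W=e^{\nu s_h}-e^{\nu\max\{g,31/16\}}$. Then $W$ is bounded, $\inf W=0$, and $\partial_tW\ge\cM^-(\nabla^2W)$ in the viscosity sense for $t<0$. Fix $N\ge1$ and let $C_R=(-2R^2,-R^2)\times B_{NR}$. The parabolic weak Harnack inequality \cite{KS,Wang} gives $\epsilon_1>0$ and $C$ such that
\[
\frac1{|C_R|}\int_{(t_1,v_1)+C_R}W^{\epsilon_1}\le CW(t_1,v_1)^{\epsilon_1}
\]
for all $t_1<0$, $v_1\in\R^n$ and $R>0$. As $R\to\infty$ the shift $(t_1,v_1)$ becomes negligible on the left. Since $\inf W=0$, the mean of $W^{\epsilon_1}$ over $C_R$ tends to zero, and hence so does the mean of $s_h-g$. The means of $D_hu$ and $\partial_eu$ over $C_R$ differ by $O(h/R)$. By \eqref{eq:gD},
\[
\liminf_{R\to\infty}\frac1{|C_R|}\int_{C_R}\partial_eu\ge1-3\sqrt{2-s_h}.
\]
We let $h\to0$ and recall that $|\nabla u|\le1$ and that $N$ is arbitrary. It follows that the gradients of the equicontinuous functions $(u(R^2t,Rv)-u(0,0))/R$ converge to $e$ in $L^1_{\mathrm{loc}}$. Every limit of these functions is thus of the form $e\cdot v+c(t)$ with $c(0)=0$. It satisfies $\cP^+\le0\le\cP^-$ in the viscosity sense, which forces $c=0$.
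\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:liouville}]
We may assume that we are in the situation of Proposition \ref{prop:blowdown}. Let $\epsilon(R)=\min_\xi R^{-1}\osc_{Q_R}(u-\xi\cdot v)$, with minimizer $\xi_R$. Then $\epsilon(R)\to0$ and $\xi_R\to e$. Suppose that $u$ is not of the asserted form, so that $\epsilon(R)>0$ for large $R$. Let $R_j$ maximize $\epsilon$ on $[j,\infty)$ and set
\[
w_j(t,v)=\frac{u(R_j^2t,R_jv)-u(0,0)-R_j\xi_{R_j}\cdot v}{R_j\epsilon(R_j)}.
\]
For $R\ge R_j$ we have $2|\xi_{2R}-\xi_R|\le\epsilon(R)+2\epsilon(2R)\le3\epsilon(R_j)$. Hence $\osc_{Q_{2^i}}w_j\le2^i(1+3i)$ for all integers $i\ge0$. Moreover $\cP^+w_j\le0\le\cP^-w_j$ in the viscosity sense. By the parabolic H\"older estimate \cite{KS,Wang}, a subsequence converges locally uniformly on $(-\infty,0]\times\R^n$. The limit $w$ solves $\partial_tw=A(e):\nabla^2w$, because $\xi_{R_j}+\epsilon(R_j)\nabla\phi\to e$ for every test function $\phi$. Being an ancient solution of a heat equation with $\osc_{Q_R}w=o(R^2)$, it is a linear function of $v$. This contradicts $\min_\xi\osc_{Q_1}(w_j-\xi\cdot v)=1$.
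\end{proof}

\section{Gradient estimates under natural growth conditions}\label{sec:grad}

Let $K,M>0$ and let $\omega\colon[0,\infty)\to[0,\infty)$ be nondecreasing with $\omega(0+)=0$. We consider coefficients $a(z,s,\xi)\in\cE$ such that, for $|s|,|s'|\le M$,
\begin{align}
|a(z,s,\xi)-a(z',s',\xi)|&\le\omega\big((1+|\xi|)d(z,z')+|s-s'|\big),\label{eq:a1}\\
|a(z,s,\xi)-a(z,s,\xi')|&\le K\frac{|\xi-\xi'|}{1+|\xi|+|\xi'|}.\label{eq:a2}
\end{align}
Up to a change of constants, these conditions follow from \eqref{eq:natural} together with $|Ya|\le K(1+|\xi|)^2$ and $|\nabla_xa|\le K(1+|\xi|)^3$. In this section all constants may depend on $n,\lambda,\Lambda,m,K,M,\omega$, and any further dependence is indicated.

\begin{theorem}\label{thm:grad}
Let $m$ be admissible and $\beta=1-(4n+2)/m$. Let $a$ satisfy \eqref{eq:a1} and \eqref{eq:a2} on $Q_1$. Suppose that $u\in S^m(Q_1)$ satisfies
\begin{equation}\label{eq:ineq}
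|Yu-a(z,u,\nabla_vu):\nabla_v^2u|\le K|\nabla_vu|^2+|f|\quad\text{a.e.\ in }Q_1
\end{equation}
and $\norm{u}_{L^\infty(Q_1)}+\norm{f}_{L^m(Q_1)}\le M$. Then, for all $z,z'\in Q_{1/2}$,
\[
|\nabla_vu(z)|\le C,\qquad|u(z)-u(z')|\le Cd(z,z'),\qquad|\nabla_vu(z)-\nabla_vu(z')|\le Cd(z,z')^\beta,
\]
where $C=C(n,\lambda,\Lambda,m,K,M,\omega)$.
\end{theorem}

In the two lemmas below, $u$ is as in the theorem. We measure slope and flatness by
\[
\ell(z,r)=\frac1r\osc_{Q_r(z)}u,\qquad E(z,r,\xi)=\frac1r\osc_{Q_r(z)}(u-\xi\cdot v).
\]
The oscillation of $\xi\cdot v$ on $Q_r(z)$ is $2r|\xi|$, so
\begin{equation}\label{eq:lE}
\big|\ell(z,r)-2|\xi|\big|\le E(z,r,\xi).
\end{equation}
The first lemma is an improvement of flatness by the compactness method of Caffarelli \cite{Caf} and Savin \cite{Savin}. It is essential that it is uniform in the size $L$ of the gradient.

\begin{lemma}\label{lem:flat}
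There is $C_*\ge1$, and for each $\sigma\in(0,1]$ there is $\eta=\eta(\sigma)\in(0,1)$, with the following property. Let $L\ge1$, let $|\nabla_vu|\le2L$ on $Q_r(z_0)\subset Q_1$, let $0<\epsilon\le\eta$, and suppose that
\begin{equation}\label{eq:flat}
E(z_0,r,\xi)\le\epsilon L,\qquad(Lr)^\beta\le\eta\epsilon
\end{equation}
for some $\xi$ with $1+|\xi|\ge\sigma L$. Then
\[
|\nabla_vu(z_0)-\xi|\le C_*\epsilon L,\qquad E(z_0,\rho,\nabla_vu(z_0))\le C_*\epsilon L(\rho/r)^\beta\quad\text{for }0<\rho\le r.
\]
\end{lemma}

\begin{proof}
A viscosity solution of $Yw=a_*:\nabla_v^2w$ with constant $a_*\in\cE$ is a distributional solution \cite{Ishii} and hence smooth \cite{Hor}. If it is continuous on $Q_1$ with $|w|\le1$, the interior estimates for the Kolmogorov equation give
\[
|\nabla_vw(0)|\le C_0,\qquad\osc_{Q_\theta}(w-\nabla_vw(0)\cdot v)\le C_0\theta^2\quad\text{for }\theta\le1/2,
\]
with $C_0=C_0(n,\lambda,\Lambda)$. Fix $\theta\le1/2$ with $2C_0\theta^2\le\theta^{1+\beta}$.

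\textbf{Claim:} If $\eta$ is small and the hypotheses hold with $\sigma/2$ in place of $\sigma$, there is $\xi'$ with $|\xi'-\xi|\le C_0\epsilon L$ and $E(z_0,\theta r,\xi')\le\theta^\beta\epsilon L$.

Consider
\[
w(z)=\frac{u(z_0\circ\delta_rz)-u(z_0)-r\xi\cdot v}{\epsilon Lr},
\]
and let $\bar a(z)$ be the value of $a(\cdot,u,\nabla_vu)$ at $z_0\circ\delta_rz$. Then $|w|\le1$ on $Q_1$. By \eqref{eq:ineq} and \eqref{eq:flat},
\[
\norm{Yw-\bar a:\nabla_v^2w}_{L^m(Q_1)}\le\frac{CLr}{\epsilon}+\frac{Mr^\beta}{\epsilon L}\le C\eta.
\]
The gradient bound and $E(z_0,r,\xi)\le L$ imply $|\xi|\le3L$, and so $|u-u(z_0)|\le4Lr$ on $Q_r(z_0)$. Hence \eqref{eq:a1} and \eqref{eq:a2} yield
\[
|\bar a-a(z_0,u(z_0),\xi)|\le\omega(10\eta)+\frac{2K\eta}{\sigma}|\nabla_vw|.
\]
Suppose that the claim fails along a sequence with $\eta_k\to0$, where the coefficients and all other data may depend on $k$. By Corollary \ref{cor:holder} we may assume that $w_k\to w$ uniformly on compact subsets of $Q_1$, and that the frozen matrices converge to some $a_*$. By Lemma \ref{lem:stab}(ii), $w$ is a viscosity solution of $Yw=a_*:\nabla_v^2w$. Thus $\osc_{Q_\theta}(w_k-\nabla_vw(0)\cdot v)\le\theta^{1+\beta}$ for large $k$. The vector $\xi_k+\epsilon_kL_k\nabla_vw(0)$ then has the required properties, a contradiction.

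We decrease $\eta$ so that $C_0\eta/(1-\theta^\beta)\le\sigma/2$, and put $r_j=\theta^jr$, $\epsilon_j=\theta^{j\beta}\epsilon$ and $\xi_0=\xi$. The second inequality in \eqref{eq:flat} holds for each pair $(r_j,\epsilon_j)$. By induction the claim produces vectors $\xi_j$ with
\[
E(z_0,r_j,\xi_j)\le\epsilon_jL,\qquad|\xi_{j+1}-\xi_j|\le C_0\epsilon_jL,\qquad1+|\xi_j|\ge\sigma L/2.
\]
Their limit is $\nabla_vu(z_0)$, so $|\xi_j-\nabla_vu(z_0)|\le C_0\epsilon_jL/(1-\theta^\beta)$. For $r_{j+1}<\rho\le r_j$ we conclude from
$E(z_0,\rho,\nabla_vu(z_0))\le\theta^{-1}E(z_0,r_j,\xi_j)+2|\xi_j-\nabla_vu(z_0)|$.
\end{proof}

The initial flatness is supplied by the Liouville theorem. We say that $u$ satisfies $H(z_0,L,R)$ if $Q_{2R}(z_0)\subset Q_1$ and
\[
\ell(z,\rho)\le4L\quad\text{for all }z\in Q_R(z_0)\text{ and }0<\rho\le R.
\]
Letting $\rho\to0$, we see that this implies $|\nabla_vu|\le2L$ on $Q_R(z_0)$.

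\begin{lemma}\label{lem:initial}
For every $\epsilon>0$ there is $N=N(\epsilon)\ge1$ such that, if $L\ge1$, $Lr\le1/N$ and $H(z_0,L,Nr)$ holds, then $E(z_0,r,\xi)\le\epsilon L$ for some $\xi\in\R^n$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $a_k,u_k,f_k,z_k,L_k,r_k$ with $N=k$. Define
\[
U_k(z)=\frac{u_k(z_k\circ\delta_{r_k}z)-u_k(z_k)}{L_kr_k},\qquad A_k(\xi)=a_k(z_k,u_k(z_k),L_k\xi).
\]
On $Q_{k/4}$ we have $|\nabla_vU_k|\le2$ and $|U_k(z)-U_k(z')|\le4d(z,z')$; for the latter, use a cylinder centred at the later of the two points. The maps $A_k$ satisfy \eqref{eq:A}. Along a subsequence, $U_k\to U$ locally uniformly on $(-\infty,0]\times\R^{2n}$ and $A_k\to A$ locally uniformly on $\R^n\setminus\{0\}$.

Let $\bar a_k(z)$ be the value of $a_k(\cdot,u_k,\nabla_vu_k)$ at $z_k\circ\delta_{r_k}z$. Then
\[
|YU_k-\bar a_k:\nabla_v^2U_k|\le4KL_kr_k+\frac{r_k}{L_k}|f_k(z_k\circ\delta_{r_k}z)|.
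\]
The last term has $L^m$-norm at most $Mr_k^\beta$, so the right-hand side tends to zero in $L^m_{\mathrm{loc}}$. For every $\xi_*\ne0$ we have
\[
|\bar a_k(z)-A(\xi_*)|\le\omega(7L_kr_kd(z,0))+|A_k(\xi_*)-A(\xi_*)|+\frac{K}{|\xi_*|}|\nabla_vU_k(z)-\xi_*|.
\]
Both parts of Lemma \ref{lem:stab} together show that $U$ is a viscosity solution of \eqref{eq:limit}. By Theorem \ref{thm:liouville}, $U=\xi\cdot v$. Hence $E(z_k,r_k,L_k\xi)/L_k=\osc_{Q_1}(U_k-U)\to0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:grad}]
We first bound the slope. As is usual when estimates are derived from Liouville theorems (see \cite{PQS}), we select a point by a weighted supremum. Let
\[
\Theta=\sup\Big\{\Big(\frac34-\norm{z}-r\Big)\ell(z,r)\colon z\in Q_{3/4},\ 0<r<\frac34-\norm{z}\Big\}.
\]
This is finite by Lemma \ref{lem:embed}. We derive a contradiction if $\Theta$ exceeds a constant $\Theta_0$. Choose $(z_0,r_0)$ such that $L=\ell(z_0,r_0)$ and $D=\frac34-\norm{z_0}-r_0$ satisfy $DL\ge\Theta/2$. In particular $L\ge\Theta/2$. For $z\in Q_{D/4}(z_0)$ and $\rho\le D/4$ we have $\frac34-\norm{z}-\rho\ge D/2$. Therefore $H(z_0,L,D/4)$ holds.

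By Corollary \ref{cor:holder} and the bound on $u$, we have $\ell(z_0,r)\le C_1r^{\alpha-1}$ whenever $Q_r(z_0)\subset Q_1$. Define $r_1$ by $C_1r_1^{\alpha-1}=L/2$. Then $r_0<r_1$, and
\begin{equation}\label{eq:small}
Lr_1=2C_1r_1^\alpha\to0,\qquad\frac{r_1}{D}\le\frac{2Lr_1}{\Theta}\to0\qquad\text{as }\Theta\to\infty.
\end{equation}
For large $\Theta$ we thus have $\ell(z_0,r_1)\le L/2$, and by continuity there is $r\in(r_0,r_1]$ with $\ell(z_0,r)=L/2$.

Let $\epsilon=\min\{\eta(1/8),1/(16C_*)\}$. If $\Theta$ is large, \eqref{eq:small} allows us to apply Lemma \ref{lem:initial}, which gives $\xi$ with $E(z_0,r,\xi)\le\epsilon L$. By \eqref{eq:lE}, $2|\xi|$ differs from $L/2$ by at most $\epsilon L$, so $|\xi|\ge L/8$. Again by \eqref{eq:small}, Lemma \ref{lem:flat} applies with $\sigma=1/8$. We arrive at the contradiction
\[
L=\ell(z_0,r_0)\le2|\nabla_vu(z_0)|+C_*\epsilon L\le\frac L2+(1+3C_*)\epsilon L\le\frac34L.
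\]

Hence $\Theta\le\Theta_0$. Now put $L=\max\{1,2\Theta_0\}$. Then $H(z_0,L,1/16)$ holds for every $z_0\in Q_{1/2}$, which proves the first two estimates. For the third, take $\sigma=1/L$ and $\epsilon=\eta(\sigma)$. The condition $1+|\xi|\ge\sigma L$ is now automatic. For a sufficiently small constant $r$, Lemmas \ref{lem:initial} and \ref{lem:flat} give
\[
E(z_0,\rho,\nabla_vu(z_0))\le C\rho^\beta\quad\text{for all }z_0\in Q_{1/2}\text{ and }\rho\le r.
\]
Let $z,z'\in Q_{1/2}$ with $t'\le t$ and $0<\rho:=d(z,z')\le r/2$. Then $Q_\rho(z')\subset Q_{2\rho}(z)$, and so
\[
2|\nabla_vu(z)-\nabla_vu(z')|\le E(z',\rho,\nabla_vu(z'))+2E(z,2\rho,\nabla_vu(z))\le C\rho^\beta.
\]
For larger distances the gradient bound suffices.
\end{proof}

\begin{remark}
The power $2$ in \eqref{eq:ineq} cannot be increased. For odd $k\ge3$ and $\delta>0$, let $u=u(v_1)$ be defined by $u^k+\delta u=v_1$. Then $|u|\le1$ on $Q_1$ and $|u''|\le C(k)|u'|^{2+1/(k-1)}$, while $u'(0)=1/\delta$. By scaling, the exponent $\beta$ is optimal already for the Kolmogorov equation.
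\end{remark}

\section{Global well-posedness in the space of kinetic maximal $L^p_\mu(L^q)$-regularity}\label{sec:global}

Let $T\in(0,\infty)$. We make the following assumptions for $z\in[0,T]\times\R^{2n}$.
\begin{enumerate}[(H1)]
\item The functions $a(z,s,\xi)\in\cE$ and $b(z,s,\xi)\in\R$ are measurable, and locally Lipschitz continuous in $(s,\xi)$ uniformly in $z$. Moreover $b(z,0,0)=0$.
\item For every $M$ there are $K$ and $\omega$ such that \eqref{eq:a1}, \eqref{eq:a2} and $|b|\le K(1+|\xi|^2)$ hold for $|s|,|s'|\le M$.
\item There is $K_0>0$ with $b(z,s,\xi)\sgn s\le K_0(1+|s|+|\xi|^2)$.
\end{enumerate}
Some condition like (H3) is needed to rule out blow-up of $u$ itself, as caused by $b=s^2$. We abbreviate $a[u]=a(\cdot,u,\nabla_vu)$ and $b[u]=b(\cdot,u,\nabla_vu)$.

\begin{theorem}\label{thm:global}
Assume (H1)--(H3) and \eqref{eq:exponents}.
\begin{enumerate}[(i)]
\item Let $u_0\in X_{\gamma,\mu}$ and $f\in\BF_\mu(0,T)$. Suppose that, for some admissible $m$,
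\begin{equation}\label{eq:uloc}
\sup_z\norm{f}_{L^m(Q_1(z)\cap\{\tau<t<T\})}<\infty\quad\text{for every }\tau>0.
\end{equation}
Then \eqref{eq:main} has a unique solution $u\in\BE_\mu(0,T)$.
\item If $\min\{p,q\}$ is admissible, then
\[
\BE_\mu(0,T)\to\BF_\mu(0,T)\times X_{\gamma,\mu},\qquad u\mapsto\big(Yu-a[u]:\nabla_v^2u-b[u],\,u(0)\big)
\]
is a homeomorphism.
\end{enumerate}
\end{theorem}

We begin with the local theory, which follows the usual lines, compare \cite[Section 9]{NZ}. By (H1) we have $b[0]=0$ and, on bounded subsets of $V$ and uniformly in time,
\begin{equation}\label{eq:lip}
\norm{a[u]-a[\tilde u]}_\infty+\norm{b[u]-b[\tilde u]}_q\le C\norm{u-\tilde u}_V.
\end{equation}
For $u\in\BE_\mu(0,\tau)$ the coefficient $a[u]$ is uniformly continuous. Theorem \ref{thm:NZ} therefore gives
\begin{equation}\label{eq:lin}
\norm{w}_{\BE_\mu(0,t)}+\sup_{[0,t]}\norm{w}_V\le C\norm{Yw-a[u]:\nabla_v^2w}_{\BF_\mu(0,t)}+C\norm{w(0)}_{X_{\gamma,\mu}}
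\end{equation}
for $w\in\BE_\mu(0,t)$. The constant does not depend on $t\le\tau$, as one sees by extending the right-hand side of the linear equation by zero.

\begin{lemma}\label{lem:local}
For all $f\in\BF_\mu(0,T)$ and $u_0\in X_{\gamma,\mu}$, problem \eqref{eq:main} has a solution in $\BE_\mu(0,\tau)$ for some $\tau>0$. Moreover, for every $\tau\le T$ and every solution $u\in\BE_\mu(0,\tau)$ there are $\delta_0,C>0$ such that each solution $\tilde u\in\BE_\mu(0,\tau)$ whose data are at distance $\delta\le\delta_0$ from those of $u$ satisfies $\norm{\tilde u-u}_{\BE_\mu(0,\tau)}\le C\delta$. In particular, solutions are unique.
\end{lemma}

\begin{proof}
Choose $u_*\in\BE_\mu(0,T)$ with $u_*(0)=u_0$ and let $P=Y-a[u_*]:\nabla_v^2$. For $h\in\BF_\mu(0,\tau)$ let $u=u_*+w$, where $Pw=h$ and $w(0)=0$. Then $u$ solves \eqref{eq:main} on $(0,\tau)$ if and only if $h$ is a fixed point of
\[
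\Psi(h)=f-Pu_*+(a[u]-a[u_*]):\nabla_v^2u+b[u].
\]
Let $\rho,\tau\le1$. By \eqref{eq:lip} and \eqref{eq:lin}, the Lipschitz constant of $\Psi$ on the ball of radius $\rho$ is at most $C(\rho+\norm{\nabla_v^2u_*}_{\BF_\mu(0,\tau)}+\tau^{1/p})$. Also $\norm{\Psi(0)}_{\BF_\mu(0,\tau)}\to0$ as $\tau\to0$. Choosing first $\rho$ and then $\tau$ small, we obtain a contraction of this ball into itself.

For the second assertion let $w=\tilde u-u$, so that
\[
Yw-a[u]:\nabla_v^2w=\tilde f-f+(a[\tilde u]-a[u]):\nabla_v^2\tilde u+b[\tilde u]-b[u].
\]
Denote the left-hand side of \eqref{eq:lin} by $\phi(t)$. This function is continuous, with $\phi(0+)\le C\delta$. As long as $\phi(t)\le1$,
\[
\phi(t)^p\le C\delta^p+C\int_0^ts^{p-\mu p}\big(1+\norm{\nabla_v^2\tilde u(s)}_q\big)^p\phi(s)^p\dx s,
\]
and both $C$ and the integral of the factor in front of $\phi(s)^p$ are bounded in terms of $u$. Gronwall's lemma gives $\phi(t)\le C\delta$. For small $\delta$ the restriction $\phi\le1$ therefore persists up to time $\tau$.
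\end{proof}

Let the data be as in Theorem \ref{thm:global}(i), and let $T^*$ be the supremum of all $\tau\le T$ for which a solution in $\BE_\mu(0,\tau)$ exists. By uniqueness we obtain a solution $u\in C([0,T^*);V)$. By Lemma \ref{lem:interior} it belongs to $S^m((0,T^*)\times\R^{2n})$.

\begin{lemma}\label{lem:bounded}
The solution $u$ is bounded on $[0,T^*)\times\R^{2n}$.
\end{lemma}

\begin{proof}
Let $F$ be the supremum in \eqref{eq:uloc} for times larger than $T^*/2$. Let $0<\tau<\min\{1,T^*/2\}$, $t_0=T^*-\tau$ and $t_1\in(t_0,T^*)$. Put $N_0=\norm{u(t_0)}_\infty$, $N=\sup_{[t_0,t_1]}\norm{u}_\infty$, $\nu=K_0/\lambda$ and
\[
W=\exp\big(\nu(u-N_0-K_0(1+N)(t-t_0))\big)-1,\qquad t\in[t_0,t_1].
\]
Then $W(t_0)\le0$. On $\{W>0\}$ we have $u>0$, and (H3) gives $YW-a[u]:\nabla_v^2W\le\nu(W+1)|f|$.

Suppose that $S=\sup W>0$. Since $u$ vanishes at infinity, $S$ is attained at a point $z_2$ with $t_2\in(t_0,t_1]$. Let $\chi=|x|^2+|v|^2$ and $H(z)=W(z)-S\chi(z_2^{-1}\circ z)$ on $(t_0,t_2]\times\R^{2n}$. The set $\{H>0\}$ lies in $Q_1(z_2)\cap\{W>0\}$, and there $\cP^+H\le\nu(S+1)|f|+CS$. Proposition \ref{prop:ABP}(i) yields
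\[
S=H(z_2)\le C\tau^\vartheta(\nu F+1)(S+1).
\]
Fix $\tau$ with $C\tau^\vartheta(\nu F+1)\le1/2$ and $K_0\tau\le1/2$. Then $S\le1$, and so $u\le N_0+(1+N)/2+1/\nu$. The same argument applies to $-u$. Hence $N\le2N_0+1+2/\nu$, independently of $t_1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:global}]
Let $\rho^2=\min\{1,T^*/4\}$ and let $z_0$ have time component in $[T^*/2,T^*)$. The function $u(z_0\circ\delta_\rho z)$ satisfies an inequality of the form \eqref{eq:ineq} with coefficient $a(z_0\circ\delta_\rho z,s,\xi/\rho)$. By Lemma \ref{lem:bounded}, (H2) and \eqref{eq:uloc}, the hypotheses of Theorem \ref{thm:grad} hold with constants independent of $z_0$. Since also $u\in C([0,T^*);V)$, we conclude that $u$ and $\nabla_vu$ are bounded and uniformly continuous on $[0,T^*)\times\R^{2n}$.

Consequently $\bar a=a[u]$ extends to a uniformly continuous function on $[0,T^*]\times\R^{2n}$. By (H1) we have $|b[u]|\le C(|u|+|\nabla_vu|)$, so $b[u]=\bar b\cdot\nabla_vu+\bar cu$ with bounded measurable $\bar b$ and $\bar c$. By Theorem \ref{thm:NZ}, the linear problem with these coefficients and data $(f,u_0)$ has a solution in $\BE_\mu(0,T^*)$. By linear uniqueness it coincides with $u$ on every shorter interval. Hence $u\in\BE_\mu(0,T^*)$.

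Suppose that $T^*<T$. As $u\in\BE_1(T^*/2,T^*)$, we have $u(T^*)\in X_{\gamma,1}$. Lemma \ref{lem:local}, with $\mu=1$ and initial time $T^*$, extends $u$ beyond $T^*$, a contradiction. This proves (i).

In the situation of (ii), H\"older's inequality shows that every $f\in\BF_\mu(0,T)$ satisfies \eqref{eq:uloc} with $m=\min\{p,q\}$. The map is thus bijective by (i). It is continuous by \eqref{eq:lip} and Theorem \ref{thm:NZ}(i), and its inverse is continuous by Lemma \ref{lem:local}.
\end{proof}

\section{Application to quasilinear kinetic diffusion equations}\label{sec:appl}

Throughout this section we assume \eqref{eq:exponents}. The equation
\[
\partial_tu+v\cdot\nabla_xu=\nabla_v\cdot(\kappa(u)\nabla_vu),\qquad\kappa\in C_b^2(\R;\cE),
\]
is solved for short times in \cite[Section 10]{NZ}. It is of the form \eqref{eq:main} with $a=\kappa(s)$ and $b=\kappa'(s)\xi\cdot\xi$, and (H1)--(H3) hold. All solutions constructed there are therefore global. For this particular equation the H\"older estimate for $u$ is already provided by \cite{GIMV}.

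An example without divergence structure is
\[
\partial_tu+v\cdot\nabla_xu=\Delta_vu+\kappa(u)\frac{\nabla_v^2u\,\nabla_vu\cdot\nabla_vu}{1+|\nabla_vu|^2}+g(z)|\nabla_vu|^2+f,
\]
where $\kappa\colon\R\to\R$ is bounded and Lipschitz continuous with $\inf\kappa>-1$, and $g$ is bounded and measurable. Here \eqref{eq:a2} holds because $\xi\otimes\xi/(1+|\xi|^2)$ is bounded and has a gradient of size $O((1+|\xi|)^{-1})$. Theorem \ref{thm:global} applies with no restriction on the size of $\kappa$, $g$ or the data.

In kinetic models the coefficients often depend on velocity averages of the solution. Since Theorem \ref{thm:grad} only asks for a modulus of continuity in $z$, this can be included.

\begin{coro}
Let $\psi\in L^1(\R^n;\R^l)$ and $\varrho_u(t,x,v)=\int\psi(w)u(t,x,v-w)\dx w$. Theorem \ref{thm:global} remains true for coefficients $a(z,u,\varrho_u,\nabla_vu)$ and $b(z,u,\varrho_u,\nabla_vu)$, provided that (H1) and (H2) hold with $(s,\varrho)$ in place of $s$, and (H3) holds uniformly in $\varrho$.
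\end{coro}

\begin{proof}
The map $u\mapsto\varrho_u$ is bounded on $C_0$ and on $L^q$, so Lemmas \ref{lem:local} and \ref{lem:bounded} are unchanged. By Corollary \ref{cor:holder}, $u$ is uniformly continuous on $[0,T^*)\times\R^{2n}$. If $d(z,z')=\delta$, then
\[
d((t,x,v-w),(t',x',v'-w))\le\delta+(|w|\delta^2)^{1/3}.
\]
By dominated convergence the bounded function $\varrho_u$ is uniformly continuous as well. Hence $(z,s,\xi)\mapsto a(z,s,\varrho_u(z),\xi)$ satisfies \eqref{eq:a2}, and \eqref{eq:a1} with a new modulus. The rest of the proof of Theorem \ref{thm:global} applies as it stands.
\end{proof}

\appendix
\section{Appendix}

Let $G$ be the fundamental solution of $Y-a_*:\nabla_v^2$ for a constant $a_*\in\cE$. It vanishes for $t<0$, is smooth away from the origin and is homogeneous of degree $-4n$. Every $w\in S^r(D)$ with compact support in a domain $D$ satisfies
\begin{equation}\label{eq:rep}
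w(z)=\int G(\zeta^{-1}\circ z)h(\zeta)\dx\zeta,\qquad h=Yw-a_*:\nabla_v^2w.
\end{equation}
The operator $\mathcal R\colon h\mapsto\nabla_v^2w$ defined by this formula is bounded on $L^r$ of a bounded time slab for all $r\in(1,\infty)$, see \cite{BCLP}.

\begin{lemma}\label{lem:embed}
If $m>4n+2$ and $u\in S^m(D)$, then $u$ is Lipschitz continuous on compact subsets of $D$ and $\nabla_vu$ is continuous.
\end{lemma}

\begin{proof}
Apply \eqref{eq:rep} to the product of $u$ with a cutoff function. By homogeneity, $|\nabla_vG(\zeta)|\le C\norm{\zeta}^{-4n-1}$ and
\[
|G(\zeta\circ z)-G(\zeta)|\le C\norm{z}\big(\norm{\zeta}^{-4n-1}+\norm{\zeta\circ z}^{-4n-1}\big).
\]
The function $\norm{\zeta}^{-4n-1}$ is locally in $L^{m/(m-1)}$. Both claims follow from H\"older's inequality and the continuity of translations in that space.
\end{proof}

\begin{lemma}\label{lem:interior}
Let $D$ be open, $1<r\le m<\infty$ and $u\in S^r(D)$. If $u$, $\nabla_vu$ and $\bar a\colon D\to\cE$ are continuous and $Yu-\bar a:\nabla_v^2u\in L^m_{\mathrm{loc}}(D)$, then $u\in S^m(D)$.
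\end{lemma}

\begin{proof}
Let $z_*\in D$, $a_*=\bar a(z_*)$ and $w=\chi u$, where the cutoff function $\chi$ is supported in a small ball $B$ around $z_*$. With $h$ as in \eqref{eq:rep} we have $h\in L^r(B)$ and
\[
h-(\bar a-a_*):\mathcal Rh=Yw-\bar a:\nabla_v^2w\in L^m(B).
\]
If $B$ is small, the operator on the left is inverted by the same Neumann series on $L^r(B)$ and on $L^m(B)$. Hence $h\in L^m$, and so $\nabla_v^2w,Yw\in L^m$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ABP}]
Let $w_j(z)=\int\rho_j(\zeta)w(\zeta\circ z)\dx\zeta$, where $(\rho_j)$ is a smooth approximate identity supported in $\{t<0\}$. Given a compact subset $\mathcal K$ of the domain, $w_j$ is smooth near $\mathcal K$ for large $j$, and $w_j\to w$ uniformly on $\mathcal K$. By left invariance, $\cP^\pm w_j\to\cP^\pm w$ in $L^m(\mathcal K)$.

For (i) take $\mathcal K=\{w\ge\epsilon\}$. A partition of unity gives $\bar a_j$ as in Theorem \ref{thm:HZ} with $\bar a_j:\nabla_v^2w_j\ge\cM^+(\nabla_v^2w_j)-1/j$ on $\mathcal K$. Choose $0\le g_j\in C_c^\infty$ with
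\[
g_j>Yw_j-\bar a_j:\nabla_v^2w_j\ \text{ on }\mathcal K,\qquad\norm{g_j}_{m_0}\le\norm{(\cP^+w)_+}_{L^{m_0}(\mathcal K)}+o(1),
\]
and let $\psi_j$ be the solution from Theorem \ref{thm:HZ}(i). Then $w_j-\psi_j$ is a strict classical subsolution on $\mathcal K$. Its maximum over $\mathcal K$ is therefore not attained in the relatively open set $\{w>\epsilon\}$. Thus $\sup_{\mathcal K}w_j\le\epsilon+o(1)+\sup_{\mathcal K}\psi_j$. We let $j\to\infty$ and then $\epsilon\to0$.

For (ii) take $\mathcal K=\overline Q_{R_0}$ and $t_0=-4R_0^2$. In the same way, with $\cM^-$ in place of $\cM^+$, we find $\bar a_j$ and $\psi_j\ge0$ such that $w_j+\psi_j$ is a nonnegative supersolution on $\mathcal K$ and $\sup_{\mathcal K}\psi_j\le C\norm{(\cP^-w)_-}_{m_0}+o(1)$. We apply Theorem \ref{thm:HZ}(ii) and let $j\to\infty$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ} F. Anceschi and Y. Zhu, \emph{On a spatially inhomogeneous nonlinear Fokker--Planck equation: Cauchy problem and diffusion asymptotics}, Anal. PDE \textbf{17} (2024).

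\bibitem{BCLP} M. Bramanti, G. Cupini, E. Lanconelli and E. Priola, \emph{Global $L^p$ estimates for degenerate Ornstein--Uhlenbeck operators}, Math. Z. \textbf{266} (2010).

\bibitem{Caf} L. Caffarelli, \emph{Interior a priori estimates for solutions of fully non-linear equations}, Ann. of Math. \textbf{130} (1989).

\bibitem{CCKS} L. Caffarelli, M. G. Crandall, M. Kocan and A. \'Swi\k{e}ch, \emph{On viscosity solutions of fully nonlinear equations with measurable ingredients}, Comm. Pure Appl. Math. \textbf{49} (1996).

\bibitem{CGG} Y.-G. Chen, Y. Giga and S. Goto, \emph{Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations}, J. Differential Geom. \textbf{33} (1991).

\bibitem{CIL} M. G. Crandall, H. Ishii and P.-L. Lions, \emph{User's guide to viscosity solutions of second order partial differential equations}, Bull. Amer. Math. Soc. \textbf{27} (1992).

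\bibitem{DNZ} H. Dietert, L. Niebel and R. Zacher, \emph{Nonlinear kinetic diffusion equations with $p$-growth}, arXiv:2605.18521.

\bibitem{DY} H. Dong and T. Yastrzhembskiy, \emph{Global $L_p$ estimates for kinetic Kolmogorov--Fokker--Planck equations in nondivergence form}, Arch. Ration. Mech. Anal. \textbf{245} (2022).

\bibitem{GN} P. Garain and K. Nystr\"om, \emph{On regularity and existence of weak solutions to nonlinear Kolmogorov--Fokker--Planck type equations with rough coefficients}, arXiv:2204.12277.

\bibitem{GH} W. Golding and C. Henderson, \emph{Global smooth solutions to the inhomogeneous Landau--Fermi--Dirac equation}, arXiv:2608.31071.

\bibitem{GIMV} F. Golse, C. Imbert, C. Mouhot and A. Vasseur, \emph{Harnack inequality for kinetic Fokker--Planck equations with rough coefficients and application to the Landau equation}, Ann. Sc. Norm. Super. Pisa Cl. Sci. \textbf{19} (2019).

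\bibitem{HZ} Z. Hao and X. Zhang, \emph{Harnack estimates for nondivergence kinetic equations}, arXiv:2609.15534.

\bibitem{Hor} L. H\"ormander, \emph{Hypoelliptic second order differential equations}, Acta Math. \textbf{119} (1967).

\bibitem{IM} C. Imbert and C. Mouhot, \emph{The Schauder estimate in kinetic theory with application to a toy nonlinear model}, Ann. H. Lebesgue \textbf{4} (2021).

\bibitem{Ishii} H. Ishii, \emph{On the equivalence of two notions of weak solutions, viscosity solutions and distribution solutions}, Funkcial. Ekvac. \textbf{38} (1995).

\bibitem{IL} H. Ishii and P.-L. Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations \textbf{83} (1990).

\bibitem{JS} T. Jin and L. Silvestre, \emph{H\"older gradient estimates for parabolic homogeneous $p$-Laplacian equations}, J. Math. Pures Appl. \textbf{108} (2017).

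\bibitem{KLN} K. Kim, H.-S. Lee and S. Nowak, \emph{Gradient estimates for nonlinear kinetic Fokker--Planck equations}, arXiv:2502.09366.

\bibitem{KS} N. V. Krylov and M. V. Safonov, \emph{A certain property of solutions of parabolic equations with measurable coefficients}, Math. USSR-Izv. \textbf{16} (1981).

\bibitem{LSU} O. A. Ladyzhenskaya, V. A. Solonnikov and N. N. Ural'tseva, \emph{Linear and quasi-linear equations of parabolic type}, Amer. Math. Soc., 1968.

\bibitem{LU} O. A. Ladyzhenskaya and N. N. Ural'tseva, \emph{A survey of results on the solubility of boundary-value problems for second-order uniformly elliptic and parabolic quasi-linear equations having unbounded singularities}, Russian Math. Surveys \textbf{41} (1986).

\bibitem{LMMNSZ} A. Loher, C. Mooney, C. Mouhot, L. Niebel, L. Silvestre and Y. Zhu, \emph{An Aleksandrov estimate for kinetic equations with rough coefficients}, arXiv:2610.13921.

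\bibitem{NZ} L. Niebel and R. Zacher, \emph{Kinetic maximal $L^p$-regularity with temporal weights and application to quasilinear kinetic diffusion equations}, arXiv:2012.07768.

\bibitem{PQS} P. Pol\'a\v{c}ik, P. Quittner and P. Souplet, \emph{Singularity and decay estimates in superlinear problems via Liouville-type theorems. Part II: Parabolic equations}, Indiana Univ. Math. J. \textbf{56} (2007).

\bibitem{Savin} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Partial Differential Equations \textbf{32} (2007).

\bibitem{Wang} L. Wang, \emph{On the regularity theory of fully nonlinear parabolic equations: I}, Comm. Pure Appl. Math. \textbf{45} (1992).

\end{thebibliography}

\end{document}
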